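\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{format=\normalfont}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Qcoh}{Qcoh}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\flop}{\mathsf{F}}
\newcommand{\cB}{\mathcal{B}}
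\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{\textsc{Complete Braid Relations for Terminal 3-fold Flops}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Start from a $3$-fold with terminal singularities of any index, and flop irreducible curves one at a time. We prove that two such sequences induce isomorphic derived equivalences if and only if they differ by braid relations, with one relation for each pair of curves that can be contracted together. The flopped curves need not be contracted by a common morphism, and the $3$-folds need not be projective or $\mathbb{Q}$-factorial. Thus the flops of every terminal $3$-fold have a Coxeter presentation, and the flop functors realise the associated positive Artin category faithfully.

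It follows that the shortest factorisation of a birational map between minimal $3$-folds is unique up to braid relations, and determines a canonical derived equivalence. We also prove that a set of curves admits a flopping contraction exactly when its iterated flops exist and are finite in number. In that case we obtain a faithful action of the fundamental group of a hyperplane complement, with no Gorenstein assumption.
\end{abstract}

\subjclass[2020]{Primary 14E30; Secondary 14F08, 14J30, 20F36, 52C35}
\maketitle
\tableofcontents

\section{Introduction}

Birational minimal models of a $3$-fold are connected by flops \cite{Kollar,KawamataConnect}, and each flop induces a derived equivalence \cite{Bridgeland,Chen,KawamataFrancia}. These theorems supply generators, and the next problem is to find the relations. Donovan and Wemyss \cite{DW} discovered that, over a fixed flopping contraction of a Gorenstein terminal $3$-fold, flop functors satisfy braid relations whose lengths are read from a finite hyperplane arrangement. Hirano and Wemyss \cite{HW1} proved that in this setting there are no further relations.

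A general minimal model lies outside this setting. It need not be Gorenstein, and the curves flopped by a birational map usually have no common contraction. This paper treats all terminal $3$-folds.
\begin{enumerate}
\item We establish braid relations in every index, and prove that they generate all relations between compositions of flop functors, whatever the configuration of curves.
\item We deduce a Coxeter presentation for the flops themselves, together with an analogue of Matsumoto's theorem on reduced words.
\item We show that the finite parabolic pieces of this structure are exactly the flopping contractions, and that each of them gives a faithful group action.
\end{enumerate}

The link between flops and Weyl groups goes back to Pinkham \cite{Pinkham} and Matsuki \cite{Matsuki}. Over a fixed cDV singularity it has been developed much further, including its affine version, in \cite{HomMMP,IW,HW2,Shimpi}, and Hirano \cite{Hirano} has recently studied modifying modules over non-Gorenstein terminal singularities. All of this later work uses an algebra that is finite over the base of a contraction. In our setting there is no such base.

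\subsection{Motivation}
Suppose that $a$ and $b$ are two flopping curves on $X$. If they can be contracted together, then flopping them alternately should lead in $d$ steps to the flop of $a\cup b$, whichever curve is taken first. If they meet in two points then they cannot be contracted together, because the fibres of a flopping contraction are trees. The alternating sequence may then continue forever, or it may stop because the next curve no longer flops. A Calabi--Yau $3$-fold can contain infinitely many flopping curves, and these need not lie on any common surface.

So there is no finite arrangement and no ambient Dynkin diagram to work with. One might therefore expect accidental relations, in which a long sequence of flops of many different curves closes up for a global reason. We show that this never happens. To see the relations in their simplest form we must flop one irreducible curve at a time, and so we work with algebraic spaces.

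\subsection{Relations Between Flop Functors}
For a terminal $3$-fold $X$, write $\Db(X)$ for the bounded derived category of its canonical covering stack. This is $\Db(\coh X)$ when $X$ is Gorenstein. A \emph{word} $w=c_1c_2\cdots c_m$ is a sequence
\[
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_m=X_w
\]
whose $i$th step is the flop of an irreducible curve $c_i\subset X_{i-1}$. Composing the flop functors gives an equivalence $\flop_w\colon\Db(X)\to\Db(X_w)$. A finite set of curves is \emph{contractible} if it is the set of exceptional curves of a flopping contraction.

Our first result supplies the relations. In the Gorenstein case it is due to \cite{DW}.

\begin{thm}[=\ref{braid}]\label{intro braid}
Let $\{a,b\}$ be a contractible pair of curves on a terminal $3$-fold. There is an integer $d\geq2$ such that the alternating words
\[
\underbrace{a\,b\,a\cdots}_{d}\qquad\text{and}\qquad\underbrace{b\,a\,b\cdots}_{d}
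\]
both end at the flop of $a\cup b$, and both induce its flop functor.
\end{thm}

Here the letters denote the successive transforms of the two curves. A \emph{braid move} replaces one of these words by the other inside a longer word, and we write $u\sim v$ if $u$ and $v$ are related by braid moves. The following is our main theorem.

\begin{thm}[=\ref{main}]\label{intro main}
Let $X$ be any terminal $3$-fold, and let $u$ and $v$ be words starting at $X$. Then
\[
X_u=X_v\ \text{ and }\ \flop_u\cong\flop_v\qquad\iff\qquad u\sim v.
\]
\end{thm}

In particular, a composition of flop functors remembers how many flops were performed. We also show that words have greatest common prefixes and a canonical normal form (\ref{normal form}).

\subsection{Relations Between Flops}
Flopping a curve and then flopping back gives the identity birational map, although not the identity functor. Adding this relation gives a purely birational statement. Its proof uses the derived category.

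\begin{thm}[=\ref{coxeter}]\label{intro coxeter}
Let $u$ and $v$ be words starting at a terminal $3$-fold $X$.
\begin{enumerate}
\item They define the same birational map if and only if they are related by braid moves, and by inserting or deleting a flop followed by its inverse.
\item If both are shortest words for the same birational map, then braid moves suffice.
\end{enumerate}
\end{thm}

This is the shape of the presentation of a Coxeter groupoid \cite{HY}. For projective models, it is a familiar principle that relations come from codimension-two faces in a cone of divisors; see for example \cite{Kaloghiros}. That principle does not apply to non-projective flops, and it does not determine the form of the relations. Indeed \ref{intro coxeter} is false for Gorenstein canonical $3$-folds (\ref{pentagon}).

\begin{cor}[=\ref{minimal models}]
Let $X\dashrightarrow Y$ be a birational map between projective $\mathbb{Q}$-factorial terminal $3$-folds with nef canonical divisors, and let $H$ be ample on $Y$. Every maximal sequence of flops of $H$-negative irreducible curves starting at $X$ ends at $Y$. All these sequences have the same length, and all induce the same derived equivalence.
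\end{cor}

\subsection{Contractions and Group Actions}
A configuration of $(-2)$-curves on a surface contracts exactly when its Coxeter group is finite. The same holds for flops.

\begin{thm}[=\ref{finite type}, \ref{arrangement}, \ref{faithful}]\label{intro finite}
A finite set $I$ of curves on a terminal $3$-fold $X$ is contractible if and only if all iterated flops of its curves exist and give only finitely many models. In that case these models correspond to the chambers of a simplicial hyperplane arrangement $\cH$ in $\mathbb{R}^I$, and the flop functors define an injective homomorphism
\[
\pi_1(\mathbb{C}^I\setminus\cH_{\mathbb{C}})\hookrightarrow\Aut\Db(X).
\]
\end{thm}

For Gorenstein $X$ the second assertion is the content of \cite{DW,HW1}.

We stress one limitation. A word involves flop functors but not their inverses, so \ref{intro main} is a statement about a positive Artin category. For sets of curves that are not contractible, we do not determine the relations in the \emph{groupoid} generated by the flop functors.

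\subsection{Null Categories and Descents}
In place of an algebra over a base, we use the category $\cN(X)$ of all sheaves with proper one-dimensional support whose twists by powers of the canonical bundle have no cohomology. This is an abelian category of finite length, and every flop acts on it by a tilt. Each flopping curve gives simple objects, though in general there are many others. We call a simple object a \emph{descent} of $w$ if $\flop_w$ moves it into negative degrees.

The key result \ref{descent} says that the descents of any word come from flopping curves, that these curves can be contracted \emph{simultaneously}, and that each can be brought to the front of the word by braid moves. The contraction is built in \ref{contraction}, from an exceptional divisor on the graph of a sequence of flops. In this way the hypothesis of \cite{DW} becomes a conclusion exactly where it is needed.

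The idea of detecting prefixes by extreme cohomological degrees is due to Brav and Thomas \cite{BT}, and was adapted to flops in \cite{HW1}. Jensen \cite{Jensen} used it to show that Artin monoids act faithfully by Rouquier complexes, recovering a theorem of Paris \cite{Paris}. The behaviour of one-dimensional sheaves under flops was studied by Toda \cite{Toda}.

\subsection{Conventions}
We work over $\mathbb{C}$. From now on a \emph{$3$-fold} is a normal, irreducible, separated, three-dimensional algebraic space of finite type with terminal singularities. It has finitely many singular points. A \emph{curve} is reduced, irreducible and proper. We write $Z_1(X)$ for the $\mathbb{Q}$-vector space with basis the curves on $X$; no equivalence relation is imposed. For $\beta\in Z_1(X)$, we write $\beta>0$ if $\beta$ is effective and nonzero, and $\deg\beta$ for the sum of its coefficients.

A \emph{model} of $X$ is a $3$-fold together with a birational map to $X$. Two models are equal if the induced birational map between them is an isomorphism.

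\section{Terminal Flops and Their Functors}

This section records the known results that we use.

\subsection{Contractions and Flops}\label{flop facts}

\begin{defin}
A finite set $I$ of curves on $X$ is \emph{contractible} if $K_X\cdot C=0$ for all $C\in I$, and there is a proper birational morphism $f\colon X\to Z$ to a normal separated algebraic space whose exceptional locus is $\bigcup_{C\in I}C$. A curve $C$ is a \emph{flopping curve} if $\{C\}$ is contractible.
\end{defin}

Given such an $f$, a \emph{neighbourhood} means an affine \'etale $Z'\to Z$ with exactly one point above each image of an exceptional curve. We shrink $Z'$ when necessary, and put $X'=X\times_ZZ'$. The following facts are standard; see \cite{Kollar} and \cite[Chapter 6]{KM}.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} For each $C\in I$ there is an effective Cartier divisor $D_C$ on $X'$ with $D_C\cdot C=1$, which meets the exceptional locus only at a chosen general point of $C$. In particular $f$ is projective over $Z'$.
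\item\label{C2} A $\mathbb{Q}$-Cartier divisor on $X'$ of degree zero on every curve of $I$ is $\mathbb{Q}$-linearly trivial, after shrinking. The space $Z$ is terminal and $K_X=f^*K_Z$. Every subset of $I$ is contractible, by a morphism over $Z$.
\item\label{C3} There is a small proper morphism $f^+\colon X^+\to Z$ from a $3$-fold, the \emph{flop of $I$}, which over $Z'$ is $\Proj\bigoplus_{m\geq0}\cO_{Z'}(-mf_*D)$ for every $f$-ample divisor $D$. Its exceptional curves form a contractible set $I^+$, whose flop is $X$.
\item\label{C4} The variety $Z'$ has only finitely many small projective modifications.
\end{enumerate}

We also use two general results. The \emph{negativity lemma} \cite[3.39]{KM} says that if $G$ is an exceptional $\mathbb{Q}$-Cartier divisor for a proper birational morphism of normal spaces, and $-G$ is relatively nef, then $G$ is effective. \emph{Artin's criterion} \cite[\S6]{Artin} says that if $G$ is a proper effective Cartier divisor on an algebraic space $W$ of finite type, and $\cO(-G)|_G$ is ample, then there is a proper morphism from $W$ that contracts each connected component of $G$ to a point and is an isomorphism elsewhere.

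\subsection{Gorenstein Flop Functors}\label{gorenstein}
In this subsection $Z$ is an affine Gorenstein terminal $3$-fold and $f\colon X\to Z$ is small and projective. A coherent sheaf $N$ on $X$ is \emph{$f$-null} if $\RR f_*N=0$. For $p\in\{0,-1\}$, the category ${}^p\Per(X)$ is the heart of the t-structure on $\Db(\coh X)$ with aisle
\begin{equation}\label{aisle}
\{E\mid \RR f_*E\in\D^{\leq0},\ \Hom(E,N[i])=0\text{ for all $f$-null $N$ and all }i<-p\}.
\end{equation}
The following properties are in \cite[\S3]{Bridgeland} and \cite[\S3]{VdB}.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} Objects of ${}^p\Per(X)$ have cohomology only in degrees $-1$ and $0$. A sheaf $E$ with $\RR^1f_*E=0$ belongs to ${}^0\Per(X)$. The objects of ${}^p\Per(X)$ killed by $\RR f_*$ are the $N[-p]$ with $N$ an $f$-null sheaf.
\item\label{P2} The projective objects of ${}^p\Per(X)$ are vector bundles. There is a projective generator, and it is a tilting bundle.
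\item\label{P3} The $f$-null sheaves form an abelian category of finite length. Each exceptional curve $C$ is isomorphic to $\mathbb{P}^1$, and the simple objects are the sheaves $\cO_C(-1)$.
\end{enumerate}

\begin{thm}[\cite{Bridgeland,Chen,VdB,BB}]\label{BC}
Let $p$ and $q$ be the projections from $X\times_ZX^+$ to $X$ and $X^+$. Then $\RR p_*\cO=\cO$ and $\RR q_*\cO=\cO$. The functor $\RR q_*\LL p^*$ is an equivalence, both on $\D(\Qcoh)$ and on $\Db(\coh)$, and it takes ${}^0\Per(X)$ onto ${}^{-1}\Per(X^+)$.
\end{thm}

\subsection{Canonical Covering Stacks}\label{stacks}
For an arbitrary $3$-fold $X$, let
\[
\cX=\Big[\Spec_X\textstyle\bigoplus_{j\in\mathbb{Z}}\cO_X(jK_X)\,\big/\,\mathbb{G}_m\Big],\qquad \Db(X)=\Db(\coh\cX).
\]
The stack $\cX$ agrees with $X$ away from finitely many points. Its dualizing sheaf $\omega$ is a line bundle. Its stabilisers are cyclic, and the fibre of $\omega$ generates the character group of each of them.

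A contraction $f\colon X\to Z$ of $I$ induces a representable morphism $f\colon\cX\to\cZ$ with $\omega=f^*\omega$. Near a point $z\in Z$ of index $r$, it is the quotient by $\mu_r$ of a contraction $\wt X\to\wt Z$ as in \S\ref{gorenstein}. Here $\wt Z$ is the index one cover of an \'etale neighbourhood of $z$, and has a single point above $z$. We call $\wt Z$ a \emph{chart}. Over a chart, $\cX^+$ pulls back to the flop of $\wt X$.

Following Kawamata \cite{KawamataFrancia}, define the \emph{flop functor}
\[
\flop_I=\RR q_*\LL p^*\colon\Db(X)\to\Db(X^+),
\]
where $p$ and $q$ are now the projections from $\cX\times_\cZ\cX^+$. This functor and its right adjoint commute with \'etale base change on $\cZ$, so $\flop_I$ is an equivalence by \ref{BC}. It is the identity away from the exceptional curves, and the projection formula gives
\begin{equation}\label{commutes}
\flop_I(E\otimes\omega)\cong\flop_I(E)\otimes\omega,\qquad \RR f^+_*\circ\flop_I\cong\RR f_*.
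\end{equation}

\section{The Null Category of a 3-fold}

In this section we attach to $X$ an abelian category on which all flops act, and we relate this action to intersection theory.

\subsection{Definition and Simple Objects}
Let $\cD(X)\subset\Db(X)$ consist of the complexes with proper support of dimension at most one. Each $E\in\cD(X)$ has a cycle class $[E]\in Z_1(X)$, given by the alternating sum of the lengths of its cohomology sheaves at the generic points of curves.

\begin{defin}
The \emph{null category} of $X$ is
\[
\cC(X)=\{E\in\cD(X)\mid \RR\Gamma(\cX,E\otimes\omega^j)=0\text{ for all }j\in\mathbb{Z}\},
\]
and $\cN(X)$ is the subcategory of sheaves in $\cC(X)$. We write $\cC$ and $\cN$ when the $3$-fold is clear.
\end{defin}

Since $\omega$ generates the characters of every stabiliser, a nonzero sheaf $T$ with finite support satisfies
\begin{equation}\label{points}
H^0(T\otimes\omega^j)\neq0\quad\text{for some }j.
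\end{equation}

\begin{lemma}\label{length}
The standard t-structure restricts to a bounded t-structure on $\cC$ with heart $\cN$. Every nonzero $E\in\cN$ has $[E]>0$, and $\cN$ has finite length.
\end{lemma}
\begin{proof}
A sheaf in $\cD(X)$ has cohomology only in degrees $0$ and $1$. Hence the hypercohomology spectral sequence degenerates, and a complex lies in $\cC$ if and only if its cohomology sheaves do. This proves the first claim. By \eqref{points} a nonzero object of $\cN$ has one-dimensional support. So $[E]>0$, and $\deg[E]$ bounds the length of any chain of subobjects.
\end{proof}

\begin{defin}
A \emph{node} of $X$ is an orbit, under $-\otimes\omega$, of isomorphism classes of simple objects of $\cN(X)$. For a set $J$ of nodes, $\cN_J$ consists of the objects of $\cN$ with all composition factors in $J$, and $\cC_J$ consists of the complexes with cohomology in $\cN_J$.

For a curve $B\subset X$, let $\nu\colon\cB\to\cX$ be the normalisation of its reduced preimage. A simple object of $\cN$, or its node, is \emph{linear on $B$} if it has the form $\nu_*M$ for a line bundle $M$ on $\cB$. Its cycle class is then $B$.
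\end{defin}

\begin{lemma}\label{simples}
Suppose that $f\colon X\to Z$ contracts $I$.
\begin{enumerate}
\item\label{simples 1} The objects of $\cN(X)$ supported on the curves of $I$ are the sheaves killed by $\RR f_*$.
\item\label{simples 2} Every simple object among these is linear on some $C\in I$, and for each $C\in I$ those that are linear on $C$ form exactly one node.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A sheaf killed by $\RR f_*$ is supported on the exceptional curves. For any $E$ with this support, $\RR f_*E$ has finite support and $\RR\Gamma(E\otimes\omega^j)=\RR\Gamma(\RR f_*E\otimes\omega^j)$. Now apply \eqref{points} on $\cZ$.

(2) We may work over one chart, where by (1) we are considering $\mu_r$-equivariant null sheaves on $\wt X$. A simple equivariant object is semisimple as a null sheaf, since its socle is invariant. By \ref{P3} it is therefore induced from the stabiliser $H\subseteq\mu_r$ of an exceptional curve $\wt C$, starting from a simple $H$-equivariant sum of copies of $\cO_{\wt C}(-1)$. Conversely every such induced object is simple.

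As $H$ is cyclic, $\cO_{\wt C}(-1)$ admits a linearisation and the irreducible representations of $H$ are characters. So the sum has one term, and the induced object is the direct image of an equivariant line bundle on the normalisation of the orbit of $\wt C$. Two linearisations differ by a character of $H$, and hence by a power of $\omega$. Finally, the orbits of exceptional curves on $\wt X$ correspond to the exceptional curves on $X$.
\end{proof}

From now on we identify a flopping curve with its node, so that $\cN_I$ and $\cC_I$ are defined for contractible $I$. By \eqref{commutes}, \ref{BC} and \ref{P1},
\begin{equation}\label{shift}
\flop_I(\cC(X))=\cC(X^+)\qquad\text{and}\qquad\flop_I(\cN_I)=\cN_{I^+}[1].
\end{equation}
Counting nodes gives $|I^+|=|I|$. In particular, the flop of a single curve $C$ has a single exceptional curve $C^+$. Writing $B^+$ for the strict transform of any other curve $B$, we obtain a bijection $B\mapsto B^+$ from the curves on $X$ to the curves on $X^+$.

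\subsection{Flops as Tilts}
In this subsection and the next, $C$ is a flopping curve with contraction $f\colon X\to Z$, and $\flop=\flop_C$.

\begin{prop}\label{tilt}
With notation as above, the following statements hold.
\begin{enumerate}
\item\label{tilt 1} For $E\in\cN(X)$, we have $\flop E\in\cC^{[-1,0]}$ and $H^{-1}(\flop E)\in\cN_{C^+}$. If $\Hom(\cN_C,E)=0$ then $\flop E\in\cN$.
\item\label{tilt 2} There is a bijection $S\mapsto S^+$ from the simple objects of $\cN(X)$ outside $\cN_C$ to the simple objects of $\cN(X^+)$ outside $\cN_{C^+}$, with the following property. The object $\flop S$ lies in $\cN$, and its only composition factor outside $\cN_{C^+}$ is one copy of $S^+$. Likewise $\flop^{-1}S^+$ lies in $\cN$, and its only composition factor outside $\cN_C$ is one copy of $S$.
\item\label{tilt 3} In \eqref{tilt 2}, $S$ is linear on $B$ if and only if $S^+$ is linear on $B^+$.
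\end{enumerate}
\end{prop}
\begin{proof}
(1) By the Leray spectral sequence, $H^0(\RR^1f_*E\otimes\omega^j)$ is a quotient of $H^1(E\otimes\omega^j)=0$. So $\RR^1f_*E=0$ by \eqref{points}, and on a chart $E$ belongs to ${}^0\Per$. By \ref{BC} and \ref{P1}, $\flop E$ has cohomology only in degrees $-1$ and $0$. The sheaf $H^{-1}(\flop E)$ is supported on $C^+$, so it lies in $\cN_{C^+}$. By \eqref{shift} we can write $H^{-1}(\flop E)[1]=\flop N$ with $N\in\cN_C$. If $N\neq0$, the truncation map gives a nonzero morphism $N\to E$.

(2) By (1), $\flop(\cC^{\leq0})\subseteq\cC^{\leq0}$ and $\flop(\cC^{\geq0})\subseteq\cC^{\geq-1}$. Taking orthogonals shows that $\flop^{-1}(\cN)\subseteq\cC^{[0,1]}$.

If $S\notin\cN_C$ is simple, then $\flop S\in\cN$ by (1). If $T\notin\cN_{C^+}$ is simple, put $N=H^1(\flop^{-1}T)$, which lies in $\cN_C$. Were $N$ nonzero, truncation would give a nonzero map from $T$ to $\flop N[-1]\in\cN_{C^+}$, which is impossible. So $\flop^{-1}T\in\cN$. Thus the isomorphism of free abelian groups
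\[
K_0(\cN(X))/K_0(\cN_C)\to K_0(\cN(X^+))/K_0(\cN_{C^+})
\]
induced by $\flop$ identifies the monoids generated by the classes of simple objects. It therefore identifies their indecomposable elements, which is the claim.

(3) The normalisations of $B$ in $\cX$ and of $B^+$ in $\cX^+$ are both finite and birational over their common image in $\cZ$, because $f$ and $f^+$ are representable. So they are the same stack $\cB$, with maps $\nu$ and $\nu^+$ satisfying $f\nu=f^+\nu^+$. Let $M$ be a line bundle on $\cB$, and put $Q=(f\nu)_*M$. Since $\omega$ is pulled back from $\cZ$, the sheaf $\nu_*M$ lies in $\cN$ if and only if $\nu^+_*M$ does. In that case both are simple, since their cycle classes have degree one. It is enough to prove that then $(\nu_*M)^+=\nu^+_*M$.

Let $E$ be either $\nu^+_*M$ or $\flop(\nu_*M)$. In both cases $E\in\cN$ and $\RR f^+_*E\cong Q$. The cone of the counit $\LL f^{+*}Q\to E$ is killed by $\RR f_*^+$. Since the fibres of $f^+$ have dimension at most one, so are its cohomology sheaves. Thus the kernel and cokernel of $f^{+*}Q\to E$ lie in $\cN_{C^+}$. Hence $f^{+*}Q\in\cN$, and it has the same composition factors outside $\cN_{C^+}$ as each of the two choices of $E$.
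\end{proof}

Sending $C$ to $C^+$ and $S$ to $S^+$ defines a bijection $s\mapsto s^+$ on nodes. By \eqref{shift} and \ref{tilt}\eqref{tilt 2}, for any set $J$ of nodes containing $C$,
\begin{equation}\label{parabolic}
\flop(\cC_J)=\cC_{J^+}.
\end{equation}

\subsection{The Action on Cycles}
Let $W_C$ be the normalisation of the graph of $X\dashrightarrow X^+$, with projections $\pi$ and $\pi^+$, and put $z=f(C)$. Choose $D=D_C$ as in \ref{C1}. By \ref{C3} its strict transform $D^+$ is $\mathbb{Q}$-Cartier, and $-D^+$ is $f^+$-ample. Set
\[
G=\pi^{+*}D^+-\pi^*D.
\]
This is supported above $z$, so it defines a $\mathbb{Q}$-Cartier $\mathbb{Q}$-divisor on $W_C$. By \ref{C2} it does not depend on $D$. Define $\varphi_C\colon Z_1(X)\to Z_1(X^+)$ by
\[
\varphi_C(C)=-C^+,\qquad\varphi_C(B)=B^++(G\cdot\widehat B)\,C^+\quad\text{for }B\neq C,
\]
where $\widehat B$ is the strict transform of $B$ on $W_C$.

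\begin{prop}\label{cycles}
With notation as above, the following statements hold.
\begin{enumerate}
\item\label{cycles 1} $G$ is effective, with support $\pi^{-1}(C)$.
\item\label{cycles 2} $[\flop E]=\varphi_C[E]$ for all $E\in\cD(X)$.
\item\label{cycles 3} $\varphi_{C^+}=\varphi_C^{-1}$, and $\varphi_C^{-1}(\pi^+_*\gamma)=\pi_*\gamma+(G\cdot\gamma)\,C$ for every curve $\gamma\subset W_C$.
\item\label{cycles 4} Let $L$ be a $\mathbb{Q}$-Cartier divisor on $X$, or on its base change to a neighbourhood for a contractible set containing $C$. Then $L^+$ is $\mathbb{Q}$-Cartier, and $L^+\cdot\varphi_C(B)=L\cdot B$ for every curve $B$ on that space.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The divisor $-G=\pi^*D+\pi^{+*}(-D^+)$ is ample over $Z'$, so $G$ is effective by the negativity lemma. Every curve above $z$ has negative intersection with $G$, and these curves cover $\pi^{-1}(C)$.

(2) We first recall a formula. Let $P$ be a perfect complex on a normal variety that is acyclic at the generic point, and let $\Div P$ be its determinant divisor \cite{KnM}. If $E$ is a bounded complex with support of dimension at most one, and $\Supp P\cap\Supp E$ is proper, then
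\begin{equation}\label{RR}
\chi(P,E)=-\Div P\cdot[E].
\end{equation}
Indeed, both sides are additive in $E$ and vanish on skyscrapers, so we may take $E$ to be the direct image of the structure sheaf of the normalisation of a component. If the component is proper, \eqref{RR} is Riemann--Roch. If not, the restriction of $P$ to it has finite length cohomology, whose alternating length is the degree of the restriction of $\Div P$.

Now write $[E]=mC+\sum_{B\neq C} m_BB$, so that $[\flop E]=m^+C^++\sum m_BB^+$ for some $m^+$. Choose $D$ to be disjoint from all curves of $\Supp E$ other than $C$. On a chart, let $\wt D$ be the pullback of $D$. The complex $\flop(\cO_{\wt D})$ is perfect by \ref{BC}. It agrees with $\cO_{\wt D}$ away from the exceptional curves, so its determinant divisor is the pullback of $D^+$. Applying \eqref{RR} to both sides of $\chi(\cO_{\wt D},E)=\chi(\flop\cO_{\wt D},\flop E)$ on the chart, and dividing by the degree $r$ of the cover, gives
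\[
m=m^+(D^+\cdot C^+)+\sum m_B\,(G\cdot\widehat B).
\]
For a simple object of $\cN_C$ we have $m=1$ and $m^+=-1$, by \eqref{shift}. Hence $D^+\cdot C^+=-1$, and the displayed equation becomes the claim.

(3) Since $-D^+\cdot C^+=1$, the divisor attached to the flop of $C^+$ is again $G$, by \ref{C2}. The first claim follows from the formula for $\varphi_C$, and so does the second when $\gamma=\widehat B$. Otherwise $\gamma$ lies above $z$, say $\pi_*\gamma=nC$ and $\pi^+_*\gamma=n^+C^+$. Then $G\cdot\gamma=-n^+-n$, and both sides equal $-n^+C$.

(4) By \ref{C2}, $L$ is $\mathbb{Q}$-linearly equivalent to $(L\cdot C)D$ near $C$. So $L^+$ is $\mathbb{Q}$-Cartier, $L^+\cdot C^+=-L\cdot C$, and $\pi^{+*}L^+-\pi^*L=(L\cdot C)G$. Intersecting the last equation with $\widehat B$ finishes the proof.
\end{proof}

\subsection{Reduced Words}\label{words}
Let $w=c_1\cdots c_m$ be a word from $X=X_0$ to $X_w=X_m$, as in the introduction. Words are read from left to right, and $|w|=m$. Put
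\[
\flop_w=\flop_{c_m}\circ\cdots\circ\flop_{c_1},\qquad\varphi_i=\varphi_{c_i}\circ\cdots\circ\varphi_{c_1},\qquad\varphi_w=\varphi_m,
\]
with $\varphi_0$ the identity. The \emph{roots} of $w$ are the cycles $\beta_i=\varphi_{i-1}^{-1}(c_i)\in Z_1(X)$.

The bijections $(-)^+$ transport a set $I$ of curves, or of nodes, to sets $I_i$ on $X_i$ and $I_w$ on $X_w$. We say that $w$ is a \emph{word on $I$} if $c_i\in I_{i-1}$ for all $i$. An element of $I$ is \emph{flopped} by $w$ if one of its transforms is a letter of $w$.

Let $W$ be the normalisation of the closure in $X_0\times\cdots\times X_m$ of a common open subset. The projections $p_i\colon W\to X_i$ are proper and birational. Let $G_i$ be the pullback to $W$ of the divisor $G$ of the $i$th flop. It is effective with support $p_{i-1}^{-1}(c_i)$, and is exceptional over every $X_j$. Applying \ref{cycles}\eqref{cycles 3} repeatedly, for every curve $\gamma\subset W$ we obtain
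\begin{equation}\label{graph}
\varphi_i^{-1}(p_{i*}\gamma)=p_{0*}\gamma+\sum_{j\leq i}(G_j\cdot\gamma)\,\beta_j.
\end{equation}

By \ref{tilt}\eqref{tilt 1}, every word satisfies the equivalent conditions
\begin{equation}\label{right exact}
\flop_w(\cC^{\leq0})\subseteq\cC^{\leq0},\qquad\flop_w^{-1}(\cC^{\geq0})\subseteq\cC^{\geq0}.
\end{equation}

\begin{defin}
A word $w$ is \emph{reduced} if $\flop_w(\cN)\subseteq\cC^{[-1,0]}$. Equivalently $\flop_w(\cC^{\geq0})\subseteq\cC^{\geq-1}$, or equivalently $\flop_w^{-1}(\cC^{\leq0})\subseteq\cC^{\leq1}$.
\end{defin}

We will see in \ref{coxeter} that the reduced words are exactly the shortest ones.

\begin{lemma}\label{reduced}
Let $w$ be a reduced word starting at $X$.
\begin{enumerate}
\item\label{reduced 1} If $w=uv$, then $u$ and $v$ are reduced.
\item\label{reduced 2} If $S\in\cN(X)$ is simple, then $\flop_wS$ lies in $\cN$ or $\cN[1]$. If $T\in\cN(X_w)$ is simple, then $\flop_w^{-1}T$ lies in $\cN$ or $\cN[-1]$.
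\item\label{reduced 3} For a flopping curve $c$ on $X_w$, the word $wc$ is reduced if and only if $\varphi_w^{-1}(c)>0$. In particular the roots of $w$ are positive.
\item\label{reduced 4} For a flopping curve $c$ on $X$ with $\varphi_w(c)>0$, the word $c^+w$ is reduced.
\item\label{reduced 5} If $w$ is nonempty, then $X_w\neq X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply \eqref{right exact} to the factorisations $\flop_u=\flop_v^{-1}\flop_w$ and $\flop_v^{-1}=\flop_u\flop_w^{-1}$.

(2) There is a triangle $A[1]\to\flop_wS\to B$ with $A,B\in\cN$. We have $\flop_w^{-1}A[1]\in\cC^{[-1,0]}$ and $\flop_w^{-1}B\in\cC^{[0,1]}$. The long exact cohomology sequence shows that both lie in $\cN$, and that $S$ is an extension of one by the other. So $A$ or $B$ is zero. The same argument applies to the equivalence $\flop_w^{-1}[1]$, which also takes $\cN$ into $\cC^{[-1,0]}$.

By \ref{length} and \ref{cycles}\eqref{cycles 2}, the two alternatives in (2) are distinguished by the sign of the cycle class. We use this below without comment.

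(3) Suppose that $\varphi_w^{-1}(c)>0$, so $\flop_w^{-1}(\cN_c)\subseteq\cN$. Let $E\in\cN(X)$ and $A=H^{-1}(\flop_wE)$. For $N\in\cN_c$,
\[
\Hom(N,A)=\Hom(N[1],\flop_wE)=\Hom(\flop_w^{-1}N[1],E)=0.
\]
So $\flop_cA\in\cN$ by \ref{tilt}\eqref{tilt 1}, and $\flop_c\flop_wE\in\cC^{[-1,0]}$. If instead $\varphi_w^{-1}(c)<0$, take a simple $T\in\cN_c$. Then $\flop_w^{-1}T[1]$ lies in $\cN$ and is sent by $\flop_c\flop_w$ into $\cN[2]$, so $wc$ is not reduced. The last claim follows using (1).

(4) Here $\flop_w(\cN_c)\subseteq\cN$. For $E\in\cN(X^+)$, the complex $\flop_{c^+}E$ is an extension of an object of $\cN$ by an object of $\cN_c[1]$, and $\flop_w$ sends both into $\cC^{[-1,0]}$.

(5) Suppose that $X_w=X$, so that $p_m=p_0$. By (3), the $p_0$-exceptional divisor $G=\sum_j(\deg\beta_j)G_j$ is effective and nonzero. By \eqref{graph} with $i=m$, it has degree zero on every curve contracted by $p_0$. The negativity lemma then shows that $-G$ is effective, a contradiction.
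\end{proof}

\section{Contractions and Braiding}

\subsection{A Contraction Theorem}
The following definition imitates the longest element of a finite Coxeter group. It does not assume that $I$ is contractible.

\begin{defin}
Let $I$ be a finite set of curves on $X$. A \emph{longest word} on $I$ is a reduced word $w$ on $I$ such that $\varphi_w^{-1}(B)<0$ for all $B\in I_w$.
\end{defin}

\begin{thm}\label{contraction}
If $I$ admits a longest word $w$, then every curve of $I$ is flopped by $w$, and $I$ is contractible.
\end{thm}
\begin{proof}
We may assume that $I$ is nonempty, and we use the notation of \S\ref{words}. The map $\varphi_c$ changes only the coefficient of $c$ in a cycle. So if $B\in I$ were never flopped, with transform $B_w$ on $X_w$, then $B$ would have coefficient $1$ in $\varphi_w^{-1}(B_w)$. This is excluded, so each curve of $I$ is flopped. A flop does not change the canonical degree of any other curve, so $K_X\cdot B=0$ for all $B\in I$.

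Let $\Gamma_i\subset X_i$ be the union of the curves in $I_i$. The flops identify the open sets $X_i\setminus\Gamma_i$, so $T=p_i^{-1}(\Gamma_i)$ is independent of $i$. We claim that
\[
T=\bigcup_j\Supp G_j.
\]
The right-hand side is contained in $T$. Suppose that $x\in T$ lies in no $\Supp G_j$, and choose $B\in I$ containing $p_0(x)$. By induction on $i$, the point $p_i(x)$ lies on the transform of $B$, and that transform is not $c_{i+1}$. So $B$ is never flopped, a contradiction.

We now construct a divisor supported on $T$ with ample conormal bundle. For a small rational $\varepsilon>0$, define linear functionals $\mu_i$ on $Z_1(X_i)$ by
\[
\mu_0=\deg,\qquad\mu_i=\varepsilon\deg\quad(0<i<m),\qquad\mu_m=-\Big(\sum_{i<m}\mu_i\varphi_i\Big)\varphi_m^{-1}.
\]
Then $\sum_i\mu_i\varphi_i=0$. For $B\in I_m$ we have $\mu_m(B)=-\deg\varphi_m^{-1}(B)+O(\varepsilon)>0$. Thus each $\mu_i$ is positive on $I_i$, and so is the degree function of an ample $\mathbb{Q}$-line bundle $A_i$ on $\Gamma_i$. Put
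\[
t_j=\sum_{i<j}\mu_i\varphi_i(\beta_j)=\deg\beta_j+O(\varepsilon),\qquad G=\sum_jt_jG_j.
\]
The roots are positive by \ref{reduced}\eqref{reduced 3}, so $t_j>0$, and $G$ is effective with support $T$. Apply $\mu_i\varphi_i$ to \eqref{graph} and sum over $i$. The terms in $p_{0*}\gamma$ cancel, and the coefficient of $G_j\cdot\gamma$ is $\sum_{i\geq j}\mu_i\varphi_i(\beta_j)=-t_j$. Hence, for every curve $\gamma\subset T$,
\[
-G\cdot\gamma=\sum_i\mu_i(p_{i*}\gamma)=\Big(\sum_ip_i^*A_i\Big)\cdot\gamma.
\]
The reduced space $T$ is finite over $\Gamma_0\times\cdots\times\Gamma_m$, so $\sum p_i^*A_i$ is ample on it. Ampleness is a numerical property and is insensitive to nilpotents. Therefore, after replacing $G$ by a Cartier multiple, $\cO(-G)|_G$ is ample.

By Artin's criterion there is a proper birational morphism $W\to Z$ contracting precisely the connected components of $T$. We may take $Z$ normal, and it is separated because $W$ is. The fibres of $p_0$ are connected, and those of positive dimension lie in $T$. As $X$ is normal, the morphism descends to $X\to Z$, and this has exceptional locus $\Gamma_0$.
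\end{proof}

\subsection{Chamber Structures}\label{chambers}
Suppose that $f\colon X\to Z$ contracts $I$, and let $w$ be a word on $I$. By \ref{C2} and induction, $X_w$ is a small modification of $Z$ with exceptional curves $I_w$. In particular all curves of $I_w$ are flopping curves. Regard $\mathbb{R}^I$ as the space of linear functionals on the span of $I$, and define the open simplicial cone
\[
\sigma_w=\{\lambda\in\mathbb{R}^I\mid\lambda(\varphi_w^{-1}B)>0\text{ for all }B\in I_w\}.
\]
For the empty word this is the positive orthant $\sigma$.

Fix a neighbourhood $Z'$ over which the divisors $D_C$ exist. A rational $\lambda$ is the degree function of $L_\lambda=\sum\lambda(C)D_C$. By \ref{cycles}\eqref{cycles 4}, $\lambda$ lies in $\sigma_w$ if and only if the strict transform of $L_\lambda$ on $X_w$ is ample over $Z'$. A small modification is determined by a relatively ample divisor. So $\sigma_w$ depends only on the model $X_w$, and different models have disjoint cones. By \ref{C4} there are finitely many of them.

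\begin{cor}\label{finite type}
For a finite set $I$ of curves on $X$, the following are equivalent.
\begin{enumerate}
\item $I$ is contractible.
\item For every word $w$ on $I$ all curves of $I_w$ are flopping curves, and only finitely many models $X_w$ arise.
\item $I$ admits a longest word.
\end{enumerate}
When these hold, every reduced word on $I$ extends to a longest word.
\end{cor}
\begin{proof}
We have just seen that (1) implies (2), and (3) implies (1) by \ref{contraction}. Assume (2). By \ref{reduced}\eqref{reduced 1} and \eqref{reduced 5}, a reduced word visits no model twice, so reduced words on $I$ have bounded length. By \ref{reduced}\eqref{reduced 2} and \eqref{reduced 3}, a reduced word on $I$ that cannot be extended is a longest word.
\end{proof}

\begin{prop}\label{longest}
If $w$ is a longest word on $I$, then $\varphi_w^{-1}(I_w)=-I$, the model $X_w$ is the flop of $I$, and $\flop_w\cong\flop_I$.
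\end{prop}
\begin{proof}
By \ref{contraction} there is a contraction $f\colon X\to Z$ of $I$. By \eqref{parabolic} and \ref{reduced}\eqref{reduced 2}, we have $\flop_w^{-1}(\cN_{I_w})\subseteq\cN_I[-1]$. Both are hearts of bounded t-structures on $\cC_I$, so they are equal, that is
\begin{equation}\label{long shift}
\flop_w(\cN_I)=\cN_{I_w}[1].
\end{equation}
Comparing simple objects gives $\varphi_w^{-1}(I_w)=-I$. Hence $\sigma_w=-\sigma$, and $Y=X_w$ is the flop of $I$.

Each factor of $\flop_w$ is an integral transform relative to $\cZ$. By convolution, $\flop_w$ has a kernel $K$ on the derived fibre product $\cX\times^{\LL}_\cZ\cY$, whose formation commutes with \'etale base change on $\cZ$. The kernel of $\flop_I$ is the structure sheaf $K'$ of the ordinary fibre product. Over the open set $U\subset\cZ$ where $f$ is an isomorphism, both kernels are canonically the structure sheaf of the diagonal. We show that this identification extends uniquely over each chart $\wt Z=\Spec R$.

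Every simple null sheaf on $\wt X$ or $\wt Y$ is a summand of the pullback of an object of $\cN_I$ or $\cN_{I_w}$. So by \eqref{long shift}, on the chart $\flop_w$ takes the null sheaves onto the null sheaves shifted by $[1]$. It also commutes with direct image to $\wt Z$. By \eqref{aisle} it therefore takes ${}^0\Per(\wt X)$ onto ${}^{-1}\Per(\wt Y)$, as does $\flop_I$.

Let $\cV$ be a projective generator of ${}^0\Per(\wt X)$, and $\Lambda=\End(\cV)$. By \ref{P2}, both $\flop_w\cV$ and $\flop_I\cV$ are vector bundles on $\wt Y$. Over $U$ they are identified, compatibly with the action of $\Lambda$. Since $\wt Y$ is normal and the exceptional locus has codimension two, the identification extends uniquely to an isomorphism of $\Lambda\otimes_R\cO_{\wt Y}$-modules.

As $\cV$ is a tilting bundle, evaluation on $\cV$ is an equivalence from kernels on $\wt X\times^{\LL}_{\wt Z}\wt Y$ to dg modules over $\Lambda\otimes^{\LL}_R\cO_{\wt Y}$. This sheaf of dg algebras has no positive cohomology, so its modules with cohomology in degree zero are the same as $\Lambda\otimes_R\cO_{\wt Y}$-modules. Thus there is a unique isomorphism $K\cong K'$ over the chart extending the given one over $U$. In particular $K$ is a sheaf. The same uniqueness holds over every affine scheme \'etale over a chart, so the local isomorphisms glue.
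\end{proof}

\begin{prop}\label{arrangement}
If $I$ is contractible, the cones $\sigma_w$ are the chambers of a simplicial hyperplane arrangement $\cH$ in $\mathbb{R}^I$, and crossing a wall corresponds to flopping a curve.
\end{prop}
\begin{proof}
The facets of $\sigma_w$ correspond to the curves $a\in I_w$. By the formula for $\varphi_a$, the cone $\sigma_{wa}$ shares the facet of $a$ and lies on its other side. Let $\cH$ be the finite set of hyperplanes spanned by facets. It suffices to prove that each $H\in\cH$ is a union of closed facets. For then no $\sigma_w$ meets $H$, since distinct cones are disjoint. So each $\sigma_w$ is a chamber of $\cH$, and every chamber is reached by crossing walls.

Take a facet $\tau\subset H$ of $\sigma_w$, corresponding to $a\in I_w$, and a facet $\rho$ of $\tau$, corresponding to a second curve $b\in I_w$. Let $v$ be a longest word on $\{a,b\}$, which exists by \ref{finite type}. By \ref{longest}, $\varphi_v^{-1}$ takes the transforms of $a$ and $b$ to $-a$ and $-b$, in some order. It takes the transform of any other curve to that curve, modulo the span of $a$ and $b$. Hence $\sigma_{wv}$ has a facet in $H$ which also has $\rho$ as a facet, and which lies on the opposite side of $\rho$ from $\tau$. The union of the closed facets in $H$ therefore has boundary of codimension at least two in $H$, and so equals $H$.
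\end{proof}

\subsection{Braid Relations}

\begin{thm}\label{braid}
Let $\{a,b\}$ be a contractible pair, and let $d$ be the number of lines in its arrangement $\cH$. There are exactly two longest words on $\{a,b\}$, namely the alternating words $\Delta(a,b)=aba\cdots$ and $\Delta(b,a)=bab\cdots$ of length $d$. Both end at the flop of $\{a,b\}$, and
\[
\flop_{\Delta(a,b)}\cong\flop_{\{a,b\}}\cong\flop_{\Delta(b,a)}.
\]
\end{thm}
\begin{proof}
A word $cc^+$ is never reduced, so a reduced word on $\{a,b\}$ alternates. Its chambers therefore turn around the origin in a fixed direction. By \ref{finite type} and \ref{longest} it can be extended until it reaches $-\sigma$, and by \ref{reduced}\eqref{reduced 3} it can be extended no further. In either direction this takes $d$ steps. The remaining claims are \ref{longest}.
\end{proof}

As in the introduction, $\sim$ denotes the equivalence relation on words generated by replacing a consecutive subword $\Delta(a,b)$ by $\Delta(b,a)$. By \ref{braid}, it preserves the length, the final model, and the isomorphism class of the functor. We call $u$ a \emph{prefix} of $w$ if $w\sim uv$ for some word $v$.

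\section{Completeness of the Braid Relations}

In this section no contraction is given, and words may involve any flopping curves.

\subsection{Descents}

\begin{defin}
A node $s$ of $X$ is a \emph{descent} of a word $w$ starting at $X$ if $\flop_wS\in\cC^{\leq-1}$ for one, and hence every, simple object $S$ in $s$.
\end{defin}

By \eqref{shift} and \eqref{right exact}, the first letter of $w$ is a descent. The next result is a strong converse. Note that a descent is not assumed to come from a curve, let alone from a curve that flops.

\begin{thm}\label{descent}
For any word $w$, the descents of $w$ are the nodes of a finite contractible set $I$ of curves. Every curve of $I$ is a prefix of $w$, and so is some longest word on $I$.
\end{thm}
\begin{proof}
We use induction on $|w|$. The empty word has no descents. Otherwise let $a$ be the first letter of $w$, and let $J$ be any finite set of descents containing $a$. Since $\cC^{\leq-1}$ is closed under extensions,
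\begin{equation}\label{all down}
\flop_w(\cN_J)\subseteq\cC^{\leq-1}.
\end{equation}

\emph{Step 1. We have $w\sim uv$, where $u$ is a reduced word on $J$ beginning with $a$, and $\flop_u^{-1}T\in\cN[-1]$ for every simple $T\in\cN_{J_u}$.}

Among the expressions $w\sim uv$ in which $u$ is a reduced word on $J$ beginning with $a$, choose one with $|u|$ maximal. This is possible, since $u=a$ is allowed and $|u|\leq|w|$. If the last condition fails for some $T$, then $\flop_u^{-1}T\in\cN_J$ by \ref{reduced}\eqref{reduced 2} and \eqref{parabolic}. By \eqref{all down},
\[
\flop_vT\cong\flop_w(\flop_u^{-1}T)\in\cC^{\leq-1},
\]
so the node of $T$ is a descent of $v$. Since $|v|<|w|$, by induction this node is a flopping curve $c$, and $v\sim cv'$. Moreover $\varphi_u^{-1}(c)=[\flop_u^{-1}T]>0$, so $uc$ is reduced by \ref{reduced}\eqref{reduced 3}. This contradicts maximality.

\emph{Step 2. There is a set $I'$ of curves, in bijection with $J$, such that at every stage of $u$ each transported node is linear on the corresponding transported curve.}

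Every node $s\in J$ is flopped by $u$. For otherwise, take $S$ in $s$ and let $T$ be its transform on $X_u$. By \ref{tilt}\eqref{tilt 2} and \eqref{parabolic}, the class of $\flop_u^{-1}T$ in $K_0(\cN_J)/K_0(\cN_{J\setminus\{s\}})$ is that of $S$. This is impossible for an object of $\cN_J[-1]$.

At a stage where $s$ is flopped it is the node of a flopping curve, so it is linear by \ref{simples}. By \ref{tilt}\eqref{tilt 3} and \ref{simples}, linearity propagates both forwards and backwards along $u$, and the supporting curve follows the bijections on curves. Two different nodes of $J$ are supported on different curves, since at the stage where one of them is flopped its curve carries only one node.

\emph{Step 3. The set $I'$ is contractible, and $J$ is its set of nodes.}

By Steps 1 and 2 and \ref{cycles}\eqref{cycles 2}, $u$ is a longest word on $I'$. So $I'$ is contractible by \ref{contraction}, and the second claim follows from \ref{simples}. Also $|J|\leq|u|\leq|w|$.

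\smallskip
The last bound shows that $w$ has finitely many descents. Taking $J$ to be all of them proves that they form a contractible set $I$, and that a longest word on $I$ is a prefix. Finally let $b\in I$ with $b\neq a$, and take $J=\{a,b\}$. Then $u=\Delta(a,b)$ by \ref{braid}, so $w\sim\Delta(b,a)v$, which begins with $b$.
\end{proof}

\subsection{The Main Theorem}

\begin{thm}\label{main}
Let $u$ and $v$ be words starting at a $3$-fold $X$. Then $u$ is a prefix of $v$ if and only if
\begin{equation}\label{order}
\flop_v\flop_u^{-1}(\cC^{\leq0})\subseteq\cC^{\leq0}.
\end{equation}
Consequently the following are equivalent.
\begin{enumerate}
\item $u\sim v$.
\item $X_u=X_v$ and $\flop_u\cong\flop_v$.
\item $\flop_u^{-1}(\cN(X_u))=\flop_v^{-1}(\cN(X_v))$ as subcategories of $\Db(X)$.
\end{enumerate}
\end{thm}
\begin{proof}
If $u$ is a prefix of $v$, then \eqref{order} follows from \eqref{right exact}. For the converse we use induction on $|u|$, the empty word being trivial. Write $u=au'$, and let $S\in\cN_a$ be simple. Then $\flop_uS\in\cC^{\leq-1}$, so $\flop_vS\in\cC^{\leq-1}$ by \eqref{order}. By \ref{descent}, $v\sim av'$ for some $v'$. Since $\flop_{v'}\flop_{u'}^{-1}\cong\flop_v\flop_u^{-1}$, by induction $u'$ is a prefix of $v'$. So $u$ is a prefix of $v$.

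Now (1) implies (2) by \ref{braid}, and (2) clearly implies (3). If (3) holds, then each of $u$ and $v$ is a prefix of the other. They therefore have the same length, and $u\sim v$.
\end{proof}

So the category whose objects are models, and whose morphisms are words modulo $\sim$, embeds in the groupoid of derived equivalences. In particular it is cancellative on both sides. It has further properties familiar from Artin monoids.

\begin{cor}\label{normal form}
Let $X$ be a $3$-fold.
\begin{enumerate}
\item\label{normal form 1} Every word $w$ satisfies $w\sim\Delta_1\Delta_2\cdots\Delta_k$, where $\Delta_i$ is a longest word on the nonempty set $I^{(i)}$ of descents of $\Delta_i\cdots\Delta_k$. The contractible sets $I^{(i)}$ are determined by the functor $\flop_w$, and $\flop_w\cong\flop_{I^{(k)}}\circ\cdots\circ\flop_{I^{(1)}}$.
\item\label{normal form 2} Any two words starting at $X$ have a greatest common prefix.
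\item\label{normal form 3} Given flopping curves on $X$, no two of which form a contractible pair, their flop--flop autoequivalences generate a free monoid.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Apply \ref{descent} and \ref{longest} repeatedly. The descents of a word depend only on its functor.

(2) Let $g$ be a common prefix of maximal length, with $u\sim gu'$ and $v\sim gv'$. By \ref{descent}, $u'$ and $v'$ have no common descent. Let $t$ be any common prefix, let $E\in\cN(X_t)$, and put $E'=\flop_g\flop_t^{-1}E$. By \ref{main} it suffices to prove that $E'\in\cC^{\leq0}$.

We know that $\flop_{u'}E'$ and $\flop_{v'}E'$ lie in $\cC^{\leq0}$. Suppose that the top cohomology of $E'$ is in degree $k\geq1$, and let $S$ be a simple quotient of it. There is a triangle $E''\to E'\to S[-k]$ with $E''\in\cC^{\leq k}$. Applying $\flop_{u'}$ and using \eqref{right exact} gives $\flop_{u'}S[-k]\in\cC^{\leq k-1}$. The same holds for $v'$, so $S$ gives a common descent, a contradiction.

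(3) Suppose that two different products of the words $cc^+$ give isomorphic functors. By \ref{main} they have the same length. After cancelling their common beginning, they start with different curves $a$ and $b$. Both are then descents of one word, so $\{a,b\}$ is contractible by \ref{descent} and \ref{C2}.
\end{proof}

\subsection{The Coxeter Presentation}
Write $\approx$ for the equivalence relation on words generated by $\sim$ and the deletion of consecutive subwords $cc^+$. It preserves $X_w$, and it preserves $\varphi_w$ by \ref{cycles}\eqref{cycles 2} and \eqref{cycles 3}.

\begin{thm}\label{coxeter}
Let $u$ and $v$ be words starting at a $3$-fold $X$.
\begin{enumerate}
\item\label{coxeter 1} $X_u=X_v$ if and only if $u\approx v$.
\item\label{coxeter 2} If $u$ and $v$ are reduced and $X_u=X_v$, then $u\sim v$.
\item\label{coxeter 3} If $u$ is not reduced, then braid moves and deletions take it to a shorter reduced word. A word is reduced if and only if it is a shortest word with its endpoints.
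\end{enumerate}
\end{thm}
\begin{proof}
We first show by induction on length that every word can be made reduced by braid moves and deletions. Write the word as $c^+w$. We may assume that $w$ is reduced. If $\varphi_w(c)>0$, then $c^+w$ is reduced by \ref{reduced}\eqref{reduced 4}. Otherwise $c$ is a descent of $w$ by \ref{reduced}\eqref{reduced 2}, so $w\sim cw'$ by \ref{descent}. Deleting $c^+c$ leaves $w'$, which is reduced by \ref{reduced}\eqref{reduced 1}. Since braid moves preserve reducedness, a word that is not reduced requires at least one deletion. This proves the first claim of (3).

(1) Suppose that $X_u=X_v$, and let $\bar v$ be the word that undoes the flops of $v$ in reverse order. Then $u\bar v$ ends at $X$. It is equivalent under $\approx$ to a reduced word, which is empty by \ref{reduced}\eqref{reduced 5}. Hence $u\approx u\bar vv\approx v$. The converse is clear.

(2) By (1), $\varphi_u=\varphi_v$. We use induction on $|u|$. If $u$ is empty then so is $v$, by \ref{reduced}\eqref{reduced 5}. Otherwise write $u=au'$. Since $a$ is a descent of $u$, we have $\varphi_v(a)=\varphi_u(a)<0$. So $a$ is a descent of $v$ by \ref{reduced}\eqref{reduced 2}, and $v\sim av'$ by \ref{descent}. The words $u'$ and $v'$ are reduced with the same endpoints, so $u'\sim v'$.

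(3) By the first claim a shortest word is reduced, and by (2) all reduced words with the same endpoints have the same length.
\end{proof}

If a model $Y$ is reached from $X$ by a word, let $\ell(X,Y)$ be the length of a reduced word $u$ from $X$ to $Y$, and put $\flop_{X,Y}=\flop_u$. By \ref{coxeter} these depend only on the birational map. Applying \ref{normal form}\eqref{normal form 1} to $u$ gives a canonical factorisation of that map into flops of contractible sets. Furthermore \ref{main} shows that
\[
\flop_{Y,Y'}\circ\flop_{X,Y}\cong\flop_{X,Y'}\quad\iff\quad\ell(X,Y')=\ell(X,Y)+\ell(Y,Y').
\]

\begin{cor}\label{minimal models}
Let $X\dashrightarrow Y$ be a birational map of projective $\mathbb{Q}$-factorial $3$-folds with nef canonical divisors, and let $H$ be ample on $Y$. Starting at $X$, repeatedly flop any flopping curve on which the strict transform of $H$ is negative. The process stops after exactly $\ell(X,Y)$ steps, it stops at $Y$, and the composition of the flop functors is $\flop_{X,Y}$.
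\end{cor}
\begin{proof}
By \cite{Kollar,KawamataConnect} the map is a composition of flops of contractible sets. So $Y$ is reached from $X$ by a word, by \ref{finite type} and \ref{longest}.

Let $X'$ be a model reached by the process, let $H'$ be the strict transform of $H$, and let $u$ be a reduced word from $X'$ to $Y$. For a flopping curve $c$ on $X'$, we have $H'\cdot c=H\cdot\varphi_u(c)$ by \ref{cycles}\eqref{cycles 4}. By \ref{reduced}\eqref{reduced 2}, this is negative exactly when $c$ is a descent of $u$. Such a curve exists if and only if $u$ is nonempty. By \ref{descent}, flopping it lowers $\ell(X',Y)$ by exactly one. Thus the process traces out a shortest word from $X$ to $Y$.
\end{proof}

\begin{remark}\label{pentagon}
The terminal hypothesis cannot be replaced by canonical. Consider the Gorenstein toric singularity given by the cone over a convex lattice pentagon. The five triangulations of the pentagon by diagonals give five small modifications with canonical singularities, and flops of irreducible curves join them in a cycle of length five. Since $\approx$ preserves the parity of the length of a word, \ref{coxeter} shows that no cycle of odd length exists for terminal $3$-folds.
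\end{remark}

\subsection{Group Actions}
Let $I$ be contractible, with arrangement $\cH$ as in \ref{arrangement}. The \emph{Deligne groupoid} of $\cH$ is generated by an arrow for each ordered pair of adjacent chambers, subject to identifying shortest positive paths with the same endpoints. For a simplicial arrangement, Deligne \cite{Deligne} proved that its vertex groups are isomorphic to $\pi_1(\mathbb{C}^I\setminus\cH_{\mathbb{C}})$, and that every morphism is a positive path followed by the inverse of a positive path.

\begin{cor}\label{faithful}
Let $I$ be a contractible set of curves on a $3$-fold $X$ of any index. The flop functors define a representation of the Deligne groupoid of $\cH$, and the induced homomorphism
\[
\pi_1(\mathbb{C}^I\setminus\cH_{\mathbb{C}})\to\Aut\Db(X)
\]
is injective.
\end{cor}
\begin{proof}
By \ref{arrangement}, positive paths are words on the transforms of $I$. Braid moves and deletions take words on $I$ to words on $I$. So by \ref{coxeter}\eqref{coxeter 3}, the shortest positive paths are the reduced words on $I$. By \ref{coxeter}\eqref{coxeter 2}, two of these with the same endpoints induce isomorphic functors, which gives the representation.

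Write an element of the kernel as a word $u$ followed by the inverse of a word $v$, both on $I$ and starting at $X$. Then $X_u=X_v$ and $\flop_u\cong\flop_v$, so $u\sim v$ by \ref{main}. Each braid move exchanges two shortest positive paths. Hence $u=v$ in the Deligne groupoid, and the element is trivial.
\end{proof}

\end{document}
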